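\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amssymb,mathtools,microtype}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Q}{\mathbb Q}
\newcommand{\F}{\mathbb F}
\newcommand{\B}{\mathcal B}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cU}{\mathcal U}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\tmax}{\otimes_{\max}}
\newcommand{\tmin}{\otimes_{\min}}
\newcommand{\at}[1]{\langle #1\rangle}
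\newcommand{\tG}{\widetilde G}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\tr}{tr}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}

\title[Corners of maximal tensor squares]{Every separable unital $C^*$-algebra is a corner of the maximal tensor square of an exact quasidiagonal algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that every separable unital $C^*$-algebra is a corner of
$A\tmax A$ for some residually finite-dimensional unital subalgebra $A$ of
the CAR algebra. It is also a corner of $A\tmax B$, where $B$ is one fixed
algebra of the same kind. The factors may instead be taken to be simple
subalgebras of a UHF algebra, each with a unique trace. We encode the linear
relations of the given algebra in a Kazhdan group built from Thompson's group
$V$, and then cover this group by an exact one. The resulting corner lies in
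the kernel of the map from the maximal to the minimal tensor product, and this
allows us to move it to quasidiagonal factors.
\end{abstract}
\maketitle

\section{Introduction}

Brown asked whether the maximal tensor product of two quasidiagonal
$C^*$-algebras is quasidiagonal \cite[Question~7.6]{Brown}. Moradi
\cite{Moradi} answered in the negative, by finding a proper isometry in the
maximal tensor square of a residually finite-dimensional (RFD) algebra. We
determine which algebras occur as corners of such squares. There is no
restriction beyond separability, even for factors inside a UHF algebra.

\begin{theorem}\label{thm:main}
Let $\mathfrak C$ be either of the following classes of separable, exact,
quasidiagonal $C^*$-algebras:
\begin{enumerate}
\item[(i)] the RFD unital subalgebras of the CAR algebra;
\item[(ii)] the simple unital subalgebras of the universal UHF algebra that
have a unique tracial state.
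\end{enumerate}
There is an algebra $B\in\mathfrak C$ with the following property. For every
separable unital $C^*$-algebra $C$ there are $A\in\mathfrak C$ and
projections $p\in A\tmax A$ and $p'\in A\tmax B$ such that
\[
p(A\tmax A)p\;\cong\;C\;\cong\;p'(A\tmax B)p'.
\]
In particular, every separable $C^*$-algebra is a hereditary subalgebra of
$A\tmax A$ for some $A\in\mathfrak C$.
\end{theorem}

Taking $C=\mathcal O_2$ gives Moradi's theorem, since a proper isometry $s$
of the corner yields the proper isometry $s+1-p$. More generally, if a
property passes to subalgebras and holds for all maximal tensor squares of
algebras in $\mathfrak C$, then it holds for every separable $C^*$-algebra.
Remark~\ref{rem:sharp} explains why the factors cannot be nuclear and cannot
both be fixed.

The factors are exact and $C$ need not be, so in general $C$ is not a
subquotient of either factor. We obtain it from a diagonal group action.
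Section~\ref{sec:kernel} reduces the theorem to finding corners in the kernel
of $E\tmax E'\to E\tmin E'$, where $E$ and $E'$ need only be exact.
Sections~\ref{sec:group}--\ref{sec:linear} realize a given algebra as a corner
of a full group algebra $C^*(Q)$, with prescribed central unitaries coming from
the center of $Q$. Section~\ref{sec:cover} moves this corner into a maximal
tensor product of reduced algebras of exact groups. Section~\ref{sec:proof}
applies the construction to one algebra from which every $C$ is obtained by
specializing central unitaries.

Groups are discrete. A \emph{corner} of an algebra $A$ is a subalgebra $pAp$
with $p\in A$ a projection. We use the standard permanence properties of
nuclearity and exactness from \cite{BO}, and the standard facts about
property~$(T)$ from \cite{BHV}. The \emph{Kazhdan projection} of a group $N$
with property~$(T)$ is the projection in $C^*(N)$ that acts, in each unitary
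representation, as the projection onto the invariant vectors.

\subsection{Earlier work on the tensor-product question}

Brown's question has a positive answer when one factor is nuclear
\cite[Proposition~7.5]{Brown}, and also for the full algebra of a free group
tensored with itself \cite[Proposition~7.4.5]{BO}. The use of Kazhdan
projections to obstruct finite-dimensional approximation goes back to
Wassermann \cite{Wassermann}. Moradi's counterexample \cite{Moradi}, the
closest earlier work, makes a diagonal Kazhdan projection equivalent to a
proper subprojection. Our corner also lies under a diagonal Kazhdan projection.

For minimal tensor products, Ozawa \cite{OzawaR} recently found an MF algebra
whose product with the hyperfinite $\mathrm{II}_1$ factor is infinite, and
\cite{OpenAI} gives two simple stably finite algebras with properly infinite
product. Such examples necessarily have a factor that is not quasidiagonal.

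\subsection{Sources of the method}

Section~\ref{sec:kernel} uses Kirchberg's description of exact algebras
\cite{Kirchberg} and an inductive limit of the kind studied by Goodearl
\cite{Goodearl} and Dadarlat \cite{Dadarlat}. The first step in our proof of
property~$(T)$ follows the strategy of Burger \cite{Burger} and Shalom
\cite{Shalom}, which turns almost invariant vectors into almost invariant
measures. Sauer and Schesler \cite{SS} have proved property~$(T)$ for related
groups, the Brin--Thompson groups $nV$ with $n$ large; we do not use their
result. Lemma~\ref{lem:overlap} is a version of Olshanski's multiplicativity
theorem \cite{Olshanski}. The isolation of a part of degree one in
Section~\ref{sec:linear} is modeled on the homogeneous decomposition of
nonlinear completely positive maps \cite{AC,Arveson}.
Section~\ref{sec:cover} combines Higman's rope trick \cite{Higman}, the Rips
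construction of Belegradek and Osin \cite{BeOs}, and the diagonal embedding of
$C^*(G)$ in $C^*_r(G)\tmax C^*_r(G)$ \cite[Chapter~8]{Pisier}.

\section{The kernel and the choice of factors}\label{sec:kernel}

Write
\[
K(A,B)=\ker(A\tmax B\longrightarrow A\tmin B).
\]
Since $K(A,B)$ is an ideal, each of its corners is a corner of $A\tmax B$.

\begin{lemma}\label{lem:kernel}
If $A\to E$ is a surjection with nuclear kernel $I$, and $B$ is exact, then
the induced map $K(A,B)\to K(E,B)$ is an isomorphism.
\end{lemma}

\begin{proof}
The sequence $0\to I\otimes B\to A\otimes B\to E\otimes B\to0$ is always exact
for the maximal norm. It is exact for the minimal norm because $B$ is exact.
The canonical map between the two sequences is an isomorphism on $I\otimes B$,
so the snake lemma applies.
\end{proof}

\begin{proposition}\label{prop:factors}
Let $\mathfrak C$ be either class in Theorem~\ref{thm:main}, and let $E$ be a
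nonzero separable unital exact $C^*$-algebra. There is $A\in\mathfrak C$ such
that, for every unital exact $B$, every corner of $K(E,B)$ is isomorphic to a
corner of $K(A,B)$.
\end{proposition}

\begin{proof}
Let $\cU=\overline{\bigcup_jM_{2^j}}$ be the CAR algebra. By Kirchberg's
theorem \cite{Kirchberg}, a separable unital exact algebra is the quotient of
a unital subalgebra of $\cU$ by an AF ideal. Choose such a subalgebra $E_0$
for $E$. Let $\cA_n$ consist of the sequences $(x_j)_{j\ge n}$, with
$x_j\in M_{2^j}$, that converge in $\cU$. Eventually constant sequences are
dense in $\cA_n$, so $\cA_n$ is AF. Let $A_n\subset\cA_n$ consist of the
sequences with limit in $E_0$.

The algebra $A_1$ is RFD, and there are unital embeddings
\[
A_1\subset C(\N\cup\{\infty\})\otimes\cU\subset\cU\otimes\cU\cong\cU.
\]
It surjects onto $E$. The kernel is an extension of an AF algebra by
$\bigoplus_jM_{2^j}$, and is therefore nuclear. Lemma~\ref{lem:kernel} shows
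that $A=A_1$ works for class (i).

For class (ii), put $k_n=2^n+1$, $d_1=1$ and $d_{n+1}=d_nk_n$. The unital
embeddings
\[
\cA_n\longrightarrow M_{k_n}(\cA_{n+1}),\qquad
x\longmapsto\diag\bigl((x_j)_{j>n},\,x_n\otimes1\bigr),
\]
define inductive limits
$A=\varinjlim M_{d_n}(A_n)\subset\cA=\varinjlim M_{d_n}(\cA_n)$.
A nonzero element of $M_{d_n}(A_n)$ has a nonzero coordinate $j$. Its image at
stage $j+1$ has a nonzero scalar matrix as a diagonal block, so it is full.
Hence $A$ is simple. At stage $m>n$, the image of $x\in M_{d_n}(A_n)$ is a
scalar matrix apart from one $d_n\times d_n$ block. Two tracial states
therefore differ on $x$ by at most $2\norm xd_n/d_m$, and so they agree.

The unital AF algebra $\cA$ has a tracial state. Its restrictions $\varphi_n$
to $1_{d_n}\otimes\cA_n$ satisfy
\[
\varphi_n(x)=(1-k_n^{-1})\tr(x_n)+k_n^{-1}\varphi_{n+1}((x_j)_{j>n}),
\]
where $\tr$ is the normalized trace. Thus $\varphi_n(x)$ is an infinite convex
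combination of the numbers $\tr(x_j)$, with rational weights. For a projection
$x$ over $\cA_n$ these numbers are rational and eventually constant. We obtain
a unital positive homomorphism $K_0(\cA)\to\Q$. By Elliott's existence theorem
for AF algebras \cite{Elliott}, it is induced by a unital $*$-homomorphism into
the universal UHF algebra. This map is injective on the simple algebra $A$, so
$A$ belongs to class (ii).

The second block of each connecting map has finite-dimensional range. Its
tensor product with $\mathrm{id}_B$ therefore vanishes on $K(M_{d_n}(A_n),B)$.
The first block is a surjection, with finite-dimensional kernel, onto a matrix
corner of $M_{d_{n+1}}(A_{n+1})$. By Lemma~\ref{lem:kernel}, it maps
$K(M_{d_n}(A_n),B)$ isomorphically onto the corresponding hereditary subalgebra
of $K(M_{d_{n+1}}(A_{n+1}),B)$. A corner of $K(A_1,B)\cong K(E,B)$ is thus
mapped isomorphically onto a corner at every stage. Maximal tensor products
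commute with inductive limits, so it is mapped isomorphically onto a corner of
$K(A,B)$.
\end{proof}

\section{The group and its local subgroups}\label{sec:group}

In Sections~\ref{sec:group}--\ref{sec:cover} we fix a nonzero separable unital
$C^*$-algebra $D\subset\B(\cH_0)$ and a countable group $\Lambda$ of central
unitaries of $D$. Choose a countable group $U_0$ of unitaries of $D$,
containing $\Lambda$ and $e^{i\pi/4}$, whose rational span $R$ is dense in $D$
and satisfies
\begin{equation}\label{eq:roots}
(1-x^*x)^{1/2}\in R\qquad(x\in R,\ \norm x\le1).
\end{equation}
Such a group is obtained by countably many enlargements, because every element
of $D$ is a rational combination of unitaries. An \emph{$R$-matrix} is a bounded
operator on a space $\ell^2(J)\otimes\cH_0$ whose entries lie in $R$, with
finitely many nonzero entries in each row and column. The $R$-matrices form a
$*$-algebra over $\Q$. Permutations of $J$ are regarded as $R$-matrices.

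\subsection{Thompson's group}

Let $X=\{0,1\}^{\N}$. For a finite word $v$, let $[v]\subset X$ be its cylinder,
and define an isometry of $\ell^2(X)$ by $s_v\delta_x=\delta_{vx}$. Thompson's
group $V$ consists of the maps $v_ix\mapsto w_ix$, where $([v_i])_{i\le n}$ and
$([w_i])_{i\le n}$ are partitions of $X$. It is finitely generated and simple
\cite{CFP}. For a nonempty clopen set $Y$, the subgroup $V_Y$ supported in $Y$
is isomorphic to $V$. The transpositions $vx\leftrightarrow wx$ of disjoint
cylinders in $Y$ generate a normal subgroup of $V_Y$, and so they generate $V_Y$.

Call a tuple of words \emph{admissible} if its cylinders are disjoint and do not
cover $X$. Every nonempty clopen set can be partitioned into $n$ cylinders for
all large $n$. It follows that, given admissible tuples $(v_i)$ and $(w_i)$ of
the same length, some $g\in V$ satisfies $gs_{v_i}=s_{w_i}$ for all $i$. For
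the same reason, $V_Y$ is transitive on the nonempty proper clopen subsets of $Y$.

\subsection{An auxiliary space}

Let $H=\SL_3(\Z)$, which has property~$(T)$. Choose a free subgroup $F\subset H$
with a basis $(h_Z)$ indexed by the clopen sets $Z\subset X$. For $x\in X$,
define $\chi_x:F\to\Z/2$ by $\chi_x(h_Z)=\mathbf1_Z(x)$. Let $\Omega$ be the
set of pairs $(x,m)$, where $x\in X$ and $m:H\to\Z/2$ satisfies
\[
m(fh)=\chi_x(f)+m(h)\qquad(f\in F,\ h\in H).
\]
The group $H$ acts on $\Omega$ by $g(x,m)=(x,m(\,\cdot\,g))$. Restricting $m$
to coset representatives identifies $\Omega$ with
$X\times(\Z/2)^{F\backslash H}$. Let $W$ be the copy of $V$ that acts on the
first coordinate of this product.

Put $\cH=\ell^2(\Omega)\otimes\cH_0$. Let $P$ and $P_Z$ be the projections on
$\cH$ defined by the conditions $m(1)=1$ and $x\in Z$. Since $h_Z$ changes
$m(1)$ by $\mathbf1_Z(x)$, we have
\begin{equation}\label{eq:switch}
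h_ZPh_Z^{-1}=P_Z(1-P)+(1-P_Z)P,\qquad gP_Zg^{-1}=P_{gZ}\quad(g\in W).
\end{equation}
Fix $\omega\in\Omega$ in the support of $P$, and let $P_\omega$ be the
projection onto $\delta_\omega\otimes\cH_0$.

\begin{lemma}\label{lem:fg}
There is a finitely generated group $U$ of unitary $R$-matrices on $\cH$ that
contains $W$, the image of $H$, the reflection $1-2P_\omega$, and $1\otimes U_0$.
\end{lemma}

\begin{proof}
Only $U_0=\{a_n:n\in\Z\}$ needs attention. We adapt the embedding method of
\cite{NN}. Choose a bijection $\Omega\cong\Z^2\times\Omega$, giving blocks
$\Omega_{j,n}$. Let $f$ act as $a_n$ on $\Omega_{j,n}$ when $j\ge0$, and as $1$
otherwise. Let $t$ shift the index $n$. Let $t_0$ increase $j$ by one in the row
$n=0$ and fix the other rows, and put $t_n=t^nt_0t^{-n}$. Then
$t^{-n}(ft_nf^{-1}t_n^{-1})t^n$ acts as $a_n$ on $\Omega_{0,0}$ and as $1$
elsewhere. If $t'$ is a permutation exchanging $\Omega_{0,0}$ with its
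complement, the group generated by $f,t,t_0,t'$ therefore contains every
$1\otimes a_n$.
\end{proof}

\subsection{The generators}

The supports of $P$ and $1-P$ have the same infinite cardinality. So there is a
permutation $\beta$ of $\Omega\sqcup\Omega$ with
\begin{equation}\label{eq:beta}
\beta\diag(P,P)\beta^*=\diag(P,0).
\end{equation}
Like every permutation, $\beta$ is a product of two permutations of order at
most two. Let $\Sigma\subset M_2(\B(\cH))$ consist of these two permutations and
the matrices
\[
\tau=\begin{pmatrix}0&1\\1&0\end{pmatrix},\quad
\rho=\frac1{\sqrt2}\begin{pmatrix}1&1\\1&-1\end{pmatrix},\quad
\kappa=\begin{pmatrix}1-P&P\\P&1-P\end{pmatrix},\quad
\tau_a=\begin{pmatrix}0&a\\a^*&0\end{pmatrix},
\]
where $a$ runs through a finite generating set of $U$. Thus $\Sigma$ is a finite
set of self-adjoint unitaries.

Put $\cK=\ell^2(X)\otimes\cH$, and let operators on any tensor factor act on
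$\cK$ in the obvious way. For a unitary $u\in M_n(\B(\cK))$ and words
$v_1,\dots,v_n$ with disjoint cylinders, put
\[
u\at{v_1,\dots,v_n}=\sum_{i,j}s_{v_i}u_{ij}s_{v_j}^*+1-\sum_is_{v_i}s_{v_i}^*.
\]
This expression is multiplicative in $u$. If the entries of $u$ lie in
$\B(\cH)$, we can \emph{subdivide}:
\begin{equation}\label{eq:subdivide}
u\at{v_1,\dots,v_n}=u\at{v_10,\dots,v_n0}\;u\at{v_11,\dots,v_n1}.
\end{equation}
Let $o=000\cdots$, and let $X_0$ be the set of eventually zero sequences, which
is the $V$-orbit of $o$. For $x\in X_0$ put
$\theta_x=1-2\,\delta_x\delta_x^*\otimes P$.

\begin{definition}
For a clopen set $Y\subset X$, let $Q_Y^\circ$ be the group generated by the
operators $u\at{v,w}$, where $u\in\Sigma$ and $[v],[w]$ are disjoint cylinders
in $Y$. Let $Q_Y$ be generated by $Q_Y^\circ$ and the $\theta_x$ with
$x\in Y\cap X_0$. Write $Q^\circ=Q_X^\circ$ and $Q=Q_X$.
\end{definition}

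The group $Q$ is a countable group of unitary $R$-matrices, and $Q_Y$ commutes
with $Q_{Y'}$ when $Y\cap Y'=\emptyset$. The elements $\tau\at{v,w}$ are the
transpositions, so $V_Y\subset Q_Y^\circ$. Subdivision gives
$gQ_Yg^{-1}=Q_{gY}$ for $g\in V$. The map $g\mapsto g\at v$ is an isomorphism
of $Q$ onto $Q_{[v]}$. Hence $Q_Y\cong Q$ for every nonempty $Y$.

We also have $U\subset Q^\circ$. Indeed, for a generator $a$ of $U$, the identity
$\tau_a\tau=\diag(a,a^*)$ shows that $Q^\circ$ contains $a\at0\,a^*\at1$,
$a\at{00}\,a^*\at1$ and $a\at{01}\,a^*\at1$. Dividing the first element by the
other two gives $a\at1$. So $Q^\circ$ contains $a\at0$, and also
$a=a\at0\,a\at1$. In particular, $\Lambda$ is a subgroup of $Q$. It is central
because it commutes with all $R$-matrices.

\section{Property \texorpdfstring{$(T)$}{(T)}}

\begin{proposition}\label{prop:T}
The group $Q$ has property~$(T)$.
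\end{proposition}

\begin{proof}
Consider a unitary representation of $Q$, omitted from the notation, with unit
vectors $\xi_n$ such that $g\xi_n-\xi_n\to0$ for all $g\in Q$. For a subgroup
$L$, let $p(L)$ be the projection onto the $L$-invariant vectors. Then
\begin{equation}\label{eq:convex}
\norm{p(L)\xi-\xi}\le\sup_{g\in L}\norm{g\xi-\xi}.
\end{equation}
If $p(L)\xi_n-\xi_n\to0$, we may replace the $\xi_n$ by $L$-invariant unit
vectors. We do this for $V$, then for $Q^\circ$, and finally for $Q$.

\smallskip\noindent\emph{Step 1: the subgroup $V$.}
For a transposition $k=\tau\at{v,w}$ and a clopen set $Z$, put
$k^Z=k\otimes P_Z+1\otimes(1-P_Z)$. Since
$\kappa\at{v,w}=k\otimes P+1\otimes(1-P)$, equation \eqref{eq:switch} gives
\[
k^Z=h_Z\,\kappa\at{v,w}\,h_Z^{-1}\,\kappa\at{v,w}\in Q.
\]
Property~$(T)$ of $H$ implies $\sup_{h\in H}\norm{h\xi_n-\xi_n}\to0$.
Consequently $\sup_Z\norm{k^Z\xi_n-\xi_n}\to0$.

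Let $k_1,\dots,k_d$ be transpositions generating $V$. For a clopen set $Y$, the
set $\{k_j^Z:Z\subset Y\}$ is a group. Let $q_j(Y)$ be the projection onto its
invariant vectors, and put
\[
T(Y)=\bigl(q_d(Y)\cdots q_1(Y)\bigr)^*\bigl(q_d(Y)\cdots q_1(Y)\bigr),
\qquad T=T(X).
\]
By \eqref{eq:convex}, $T\xi_n-\xi_n\to0$. If $Y$ and $Y'$ are disjoint, then
$q_i(Y)$ commutes with $q_j(Y')$, and $q_j(Y\cup Y')=q_j(Y)q_j(Y')$. Therefore
$T(Y\cup Y')=T(Y)T(Y')$, and all the positive contractions $T(Y)$ commute.

Let $\Pi=\mathbf1_{(0,1)}(T)$. Since $T\le T(Y)\le1$, joint Borel functional
calculus defines
\[
M(Y)=\frac{\log T(Y)}{\log T}\,\Pi,\qquad0\le M(Y)\le\Pi.
\]
The function $M$ is finitely additive, $M(X)=\Pi$, and $gM(Y)g^{-1}=M(gY)$ for
$g\in W$. Put $\mu_n(Y)=\langle M(Y)\xi_n,\xi_n\rangle$. By transitivity of $W$,
we have $\mu_n(Y)-\mu_n(Y')\to0$ for any two nonempty proper clopen sets.
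Partition $X$ into three nonempty clopen sets $Y_1,Y_2,Y_3$. Comparing $Y_i$
with $Y_i\cup Y_j$, for $i\ne j$, gives $\mu_n(Y_j)\to0$. Hence
$\norm{\Pi\xi_n}^2=\mu_n(X)\to0$.

As $T\xi_n-\xi_n\to0$, we also have $\mathbf1_{\{0\}}(T)\xi_n\to0$. Thus
$\mathbf1_{\{1\}}(T)\xi_n-\xi_n\to0$. A vector fixed by $T$ is fixed by each
$q_j(X)$, and hence by each $k_j^X=k_j$. So we may assume that the $\xi_n$ are
$V$-invariant.

\smallskip\noindent\emph{Step 2: the subgroup $Q^\circ$.}
Fix $u\in\Sigma$. For an admissible pair $(v,w)$, let $L(v,w)$ be generated by
all $u\at{vz,wz}$, where $z$ is a finite word, and put $f(v,w)=p(L(v,w))$.
Because $u^2=1$, a nontrivial element of $L(v,w)$ is a product of $m\ge1$
copies of $u$ on disjoint pairs of cylinders. By subdivision, $u\at{v,w}$ is
also a product of $m$ such copies. The two elements are therefore conjugate
under $V$. For a $V$-invariant vector $\xi$, \eqref{eq:convex} gives
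\begin{equation}\label{eq:fu}
\norm{f(v,w)\xi-\xi}\le\norm{u\at{v,w}\xi-\xi}.
\end{equation}

The projections $f(v,w)\le f(vz,wz)$ are conjugate under $V$. Their values at
$\xi$ have the same norm, so they are equal. In particular,
$f(v0,w0)\xi=f(v1,w1)\xi$. Applying elements of $V$, we get
$f(v,w)\xi=f(v',w')\xi$ whenever $(v,w,v',w')$ is admissible. Any two admissible
pairs can be refined and then compared with a third pair disjoint from both.
Hence $f_u\xi=f(v,w)\xi$ does not depend on the pair.

The vector $f_u\xi$ is $V$-invariant, since each element of $V$ carries a
sufficiently fine admissible pair to another one. It is also fixed by every
$u\at{v,w}$. The maps $f_u$, $u\in\Sigma$, are thus projections on the space of
$V$-invariant vectors. They commute, because they can be computed on disjoint
pairs. So $\prod_uf_u\xi_n$ is $Q^\circ$-invariant, and its distance from
$\xi_n$ tends to zero by \eqref{eq:fu}.

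\smallskip\noindent\emph{Step 3: the group $Q$.}
Given distinct $x_1,\dots,x_m\in X_0$ with $m\ge2$, write $x_{m-1}=vo$ and
$x_m=wo$, where $[v]$ and $[w]$ are disjoint and avoid the other points. By
\eqref{eq:beta}, the element $\beta\at{v,w}\in Q^\circ$ conjugates
$\theta_{x_1}\cdots\theta_{x_m}$ to $\theta_{x_1}\cdots\theta_{x_{m-1}}$. Every
nontrivial product of the commuting involutions $\theta_x$ is therefore
$Q^\circ$-conjugate to $\theta_o$.

For a nonempty proper clopen set $Y$, let $f_Y$ be the projection onto the
vectors fixed by all $\theta_x$ with $x\in Y\cap X_0$. If $\xi$ is
$Q^\circ$-invariant, then $\norm{f_Y\xi-\xi}\le\norm{\theta_o\xi-\xi}$.
The projections $f_Y$ decrease with $Y$ and are conjugate under $V$. As in
Step~2, $f_Y\xi$ is the same for nested sets, and so it is independent of $Y$.
This vector is fixed by every $\theta_x$ and by every $Q^\circ_{X\setminus Y}$,
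and these generate $Q$. For large $n$, the vector $f_Y\xi_n$ is thus nonzero and
$Q$-invariant.
\end{proof}

\section{A corner on which the group acts linearly}\label{sec:linear}

For a nonempty clopen set $Y$, let $p_Y\in C^*(Q_Y)\subset C^*(Q)$ be the
Kazhdan projection. In this section, products of group elements with elements
of $C^*(Q)$ are formed in $C^*(Q)$. A linear combination of group elements alone
always means an operator on $\cK$. We write $I$ for the identity of $\cK$, so
that $-I$ and $iI$ are elements of $Q$.

\begin{lemma}\label{lem:overlap}
If $Y\cap Y'\ne\emptyset$, then $p_Yp_{Y'}=p_{Y\cup Y'}$.
\end{lemma}

\begin{proof}
We may assume $Y'\not\subset Y$. Let $\xi$ be a $Q_{Y'}$-invariant vector in
some representation, and let $Y_1$ be clopen with
$Y\subset Y_1\subsetneq Y\cup Y'$. Both $Y\cap Y'$ and $Y_1\cap Y'$ are nonempty
proper subsets of $Y'$, so $gY=Y_1$ for some $g\in V_{Y'}$. Thus
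$\norm{p_{Y_1}\xi}=\norm{p_Y\xi}$. Since $p_{Y_1}\le p_Y$, we get
$p_{Y_1}\xi=p_Y\xi$. By subdivision, the groups $Q_{Y_1}$ generate
$Q_{Y\cup Y'}$. Hence $p_Y\xi=p_{Y\cup Y'}p_Y\xi=p_{Y\cup Y'}\xi$.
\end{proof}

Let $v_j=1^{j-1}0$ for $j\ge1$. For a finite set $J$ of positive integers, put
\[
Z_J=\bigcup_{j\in J}[v_j],\qquad e_J=p_{X\setminus Z_J}-p_X,\qquad e=e_{\{1\}}.
\]
The projection $e_J$ commutes with $Q_{Z_J}$, and $ge_J=e_J$ for
$g\in Q_{X\setminus Z_J}$. Lemma~\ref{lem:overlap} gives
\begin{equation}\label{eq:meet}
e_Je_{J'}=e_{J\cap J'},\qquad e_\emptyset=0.
\end{equation}

Let $\cG_n\subset M_n(\B(\cK))$ be the group generated by the diagonal matrices
with entries in $Q$, the permutation matrices, and the copies $\rho_{ij}$ of
$\rho$ in coordinates $i,j$. We identify $u\in\cG_n$ with
$u\oplus1\in\cG_{n+1}$ and with $u\at{v_1,\dots,v_n}\in Q$. Then
\begin{equation}\label{eq:column}
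ue=u'e\quad\text{whenever $u,u'\in\cG_n$ have the same first column.}
\end{equation}
Indeed, the unitary $u''=u^{-1}u'$ has the first row and column of the identity
matrix. So $u''\at{v_1,\dots,v_n}=u''\at{v_{n+1},v_2,\dots,v_n}$, and this
element lies in $Q_{[1]}$.

Define the self-adjoint element $c=e\rho_{1j}e$. Conjugation by permutations
fixing $1$ shows that it does not depend on $j\ge2$. For $n=2^k$, put
\[
J_n=\{1,\dots,n\},\qquad\rho^{(n)}=\rho^{\otimes k}\in\cG_n,\qquad
\Phi_n=\rho^{(n)}e.
\]
We have $\Phi_n^*\Phi_n=e$ and $e_{J_n}\Phi_n=\Phi_n$. The first column of
$\rho^{(n)}$ is constant, so \eqref{eq:column} gives $\pi\Phi_n=\Phi_n$ for
every permutation $\pi$ of $J_n$. The matrices $\rho^{(2n)}$ and
$(\rho^{(n)}\oplus\rho^{(n)})\rho_{1,n+1}$ have the same first column. Therefore
\begin{equation}\label{eq:halving}
e_{J_n}\Phi_{2n}=\rho^{(n)}e_{J_n}\rho_{1,n+1}e
=\rho^{(n)}e_{J_n}e_{\{1,n+1\}}\rho_{1,n+1}e=\Phi_nc.
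\end{equation}

\begin{lemma}\label{lem:gap}
The spectrum of $c^2$ is contained in $[0,1/4]\cup\{1/2\}$.
\end{lemma}

\begin{proof}
Fix $n=2^k\ge4$. By \eqref{eq:meet}, there are orthogonal projections $f_S$,
indexed by the nonempty sets $S\subset J_n$, such that
$e_J=\sum_{S\subset J}f_S$ for $J\subset J_n$. By \eqref{eq:halving} and
permutation invariance, $\Phi_n^*e_J\Phi_n=c^{2j}$ whenever $|J|=2^{-j}n$.
Here $j\in\{0,1,2\}$ and $c^0=e$. Averaging over these sets $J$ gives
\[
c^{2j}=\sum_S\binom{2^{-j}n}{|S|}\binom n{|S|}^{-1}\Phi_n^*f_S\Phi_n.
\]
For $|S|=m$ and $j=1,2$, the coefficient lies in $[0,2^{-jm}]$. It tends to
$2^{-jm}$ when $m$ is fixed and $n\to\infty$. The error thus tends to zero
uniformly in $1\le m\le n$, and so, in norm,
\[
\bigl(c^2-\tfrac12e\bigr)\bigl(c^2-\tfrac14e\bigr)
=\lim_n\sum_S\bigl(2^{-|S|}-\tfrac12\bigr)\bigl(2^{-|S|}-\tfrac14\bigr)
\Phi_n^*f_S\Phi_n\ge0.
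\]
The formula with $j=1$ also gives $c^2\le e/2$.
\end{proof}

By the lemma, $q=\mathbf1_{\{1/\sqrt2\}}(c)$ is a projection in $C^*(Q)$, and
$q\le e$. For $g\in Q$, the element $g\at0=\diag(g,1)$ commutes with $e$ and
satisfies $g\at0e=\diag(g,g)e$. The matrix $\diag(g,g)$ commutes with $e$ and
with $\rho_{12}$. Hence $g\at0$ commutes with $c$, and
\[
\sigma(g)=g\at0\,q
\]
defines a homomorphism from $Q$ to the unitary group of $qC^*(Q)q$. Let
$\cR\subset\B(\cK)$ be the rational span of $Q$.

\begin{lemma}\label{lem:linear}
The map $\sigma$ extends to a $\Q$-linear $*$-homomorphism
$\cR\to qC^*(Q)q$.
\end{lemma}

\begin{proof}
Let $\pi_j$ be the transposition $(1\,j)$, with $\pi_1=1$, and let $n=2^k$.
Equation \eqref{eq:halving} gives $e\Phi_nq=c^kq=n^{-1/2}q$. By permutation
invariance, $e_{\{j\}}\Phi_nq=n^{-1/2}\pi_jq$ for $j\le n$. The projections
$e_{\{j\}}$ are orthogonal, and we have just shown that
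$q\Phi_n^*(1-\sum_{j\le n}e_{\{j\}})\Phi_nq=0$. So
\begin{equation}\label{eq:spread}
\Phi_nq=n^{-1/2}\sum_{j=1}^n\pi_jq.
\end{equation}
If $d=\diag(g_1,\dots,g_n)$ with $g_j\in Q$, then \eqref{eq:column} gives
\begin{equation}\label{eq:diag}
d\pi_jq=\pi_j\sigma(g_j).
\end{equation}
Put $u=\rho^{(n)}d\rho^{(n)}$. The last two formulas imply
$quq=\frac1n\sum_j\sigma(g_j)$.

Suppose that $\sum_jg_j=0$ in $\B(\cK)$. Then $u_{11}=0$, so $u$ and
$\pi_{n+1}u$ have the same first column. By \eqref{eq:column} and \eqref{eq:meet},
\[
eue=e\pi_{n+1}ue=\pi_{n+1}e_{\{n+1\}}e_{J_n}ue=0.
\]
Hence $\sum_j\sigma(g_j)=0$. In particular, $\sigma(-I)=-q$. Any rational
relation among elements of $Q$ can be brought to the form
$\sum_{j\le2^k}g_j=0$: clear denominators, absorb signs using $-I$, double the
relation, and add pairs $I,-I$. Thus $\sigma$ respects all rational relations.
\end{proof}

\begin{proposition}\label{prop:corner}
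There are a projection $r\in C^*(Q)$ and a $*$-isomorphism
$\psi:D\to rC^*(Q)r$ such that $\psi(z)=zr$ for all $z\in\Lambda$.
\end{proposition}

\begin{proof}
The unitary $\sigma(iI)$ of $qC^*(Q)q$ commutes with $\sigma(\cR)$ and has
square $-q$. So $q'=\frac12(q-i\sigma(iI))$ is a projection commuting with
$\sigma(\cR)$, and $\sigma(iI)q'=iq'$. The projection
\[
\epsilon=\delta_o\delta_o^*\otimes P_\omega=\tfrac12(I-\theta_o)P_\omega
\]
belongs to $\cR$ and commutes with $R\subset\cR$. Since $Q$ consists of
$R$-matrices, $\epsilon\cR\epsilon=\epsilon R$. Put
\[
\psi(x)=q'\sigma(\epsilon x)\quad(x\in R),\qquad r=\psi(1).
\]
This is a $\Q(i)$-linear $*$-homomorphism. By \eqref{eq:roots},
$\psi(x)^*\psi(x)\le r$ when $\norm x\le1$. So $\psi$ is contractive and extends
to a $*$-homomorphism $D\to rC^*(Q)r$. For $z\in\Lambda$ we have
$zr=z\at0\,z\at1\,r=\sigma(z)r=\psi(z)$.

In the defining representation of $Q$ on $\cK$, the element $p_Y$ acts as the
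projection onto $\ell^2(X\setminus Y)\otimes\cH$, because
$(-I)\at v\in Q_Y$ for $[v]\subset Y$. Thus $e$, $\sqrt2c$, $q$ and $q'$ all act
as $s_0s_0^*$, and $\psi(x)$ acts as $s_0\epsilon xs_0^*$. This proves that
$\psi$ is injective.

To prove surjectivity, we first show that
\begin{equation}\label{eq:local}
r\le p_{X\setminus[0^l]}\qquad(l\ge2).
\end{equation}
Certainly $r\le p_{[1]}$. If $g\in Q_{X\setminus[0^{l-1}]}$, then
$g\epsilon=\epsilon$, so $g\at0r=r$. Hence $r\le p_{[0]\setminus[0^l]}$.
Now let $b=(-I)\at1$, so that $\sigma(b)r=r$. By \eqref{eq:spread} and
\eqref{eq:diag}, left multiplication by $\diag(1,b)$ fixes
$\rho_{12}r=2^{-1/2}(r+\pi_2r)$. Therefore $tr=r$, where
\[
t=\rho_{12}\diag(1,b)\rho_{12}=\tau\at{01,101}.
\]
It follows that $r\le p_{t[1]}$. The set $t[1]=([1]\setminus[101])\cup[01]$
meets both $[1]$ and $[0]\setminus[0^l]$. Two applications of
Lemma~\ref{lem:overlap} give \eqref{eq:local}.

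Let $\nu$ be the uniform product measure on $X$. We claim that for each
$g\in Q$ there are clopen sets $Y\ni o$ of arbitrarily small measure, and
elements $g'\in Q_Y$, with $gr=g'r$. We use induction on the length of $g$ in
the generators $\theta_x$ and $u\at{v,w}$. Suppose $gr=g'r$ with $g'\in Q_Y$.
By \eqref{eq:local}, left multiplication by $Q_{X\setminus Y}$ fixes $g'r$.
To treat $\theta_xg$, add a small cylinder around $x$ to $Y$. To treat
$u\at{v,w}g$, subdivide $u\at{v,w}$ into commuting factors $u\at{vz,wz}$ whose
cylinders each lie inside or outside $Y$. The factors with both cylinders
outside $Y$ fix $g'r$ and may be discarded. The cylinders of the other factors
have total measure at most $(1+2^{||v|-|w||})\nu(Y)$. Adding them to $Y$
completes the induction.

Given $g\in Q$, choose such $Y\ne X$ and $g'$, and choose $l\ge2$ with
$[0^l]\subset Y$. There is $h\in V_{X\setminus[0^l]}$ with $hY\subset[0]$.
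Then $hg'h^{-1}=g''\at0$ for some $g''\in Q$. Since $hr=r$ by \eqref{eq:local},
\[
rgr=rg'r=r\,g''\at0\,r=q'\sigma(\epsilon g''\epsilon)\in\psi(R).
\]
The range of $\psi$ is closed, so it equals $rC^*(Q)r$.
\end{proof}

\section{An exact cover and its diagonal projection}\label{sec:cover}

\begin{lemma}\label{lem:rips}
Every finitely generated group $\Gamma$ is a quotient $G/N$, where $G$ is a
countable exact group and
\begin{enumerate}
\item[(a)] $N$ is infinite and has property~$(T)$;
\item[(b)] every $g\in G\setminus\{1\}$ has infinitely many $N$-conjugates;
\item[(c)] $C^*_r(N)$ has a unique tracial state.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\Gamma=\F_m/L$ with $m\ge2$, and let $S=\F_m*_L\F_m$. Denote the bases of
the two factors by $(x_i)$ and $(x_i')$. The kernel of the folding map
$S\to\F_m$ acts freely on the Bass--Serre tree, so it is free. Thus $S$ is exact.
Let $\phi:S\to\Gamma$ be the quotient map on the first factor and trivial on the
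second. Let $\Gamma'$ be the HNN extension of $S\times\Gamma$ with relations
$t(s,1)t^{-1}=(s,\phi(s))$.

The group $\Gamma'$ is finitely presented relative to $S$. As additional
generators take $t$ and the generators $y_1,\dots,y_m$ of $\Gamma$, with relations
\[
[y_i,x_j]=[y_i,x_j']=1,\qquad tx_it^{-1}=x_iy_i,\qquad tx_i't^{-1}=x_i'.
\]
The relations of $\Gamma$ follow from these. Indeed, for $w\in L$ we have
$w(x)=w(x')$ in $S$, and hence
$w(x)w(y)=tw(x)t^{-1}=tw(x')t^{-1}=w(x)$.

We apply the following theorem of Belegradek and Osin
\cite[Theorem~1.1 and its proof]{BeOs}. Let $\Gamma'$ be finitely generated and
finitely presented relative to $S$, and let $H_0$ be a nonelementary hyperbolic
group. Then $\Gamma'=G'/N$, where $N$ is a quotient of $H_0$ and $G'$ is
hyperbolic relative to a proper subgroup isomorphic to $S$. Moreover, $N$ is
\emph{suitable}. This means that the set $N^0$ of elements of $N$ that have
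infinite order and are not conjugate into $S$ is nonempty, and that
\[
\bigcap_{h\in N^0}\{g\in G':g^{-1}h^kg=h^{\pm k}\text{ for some }k\ge1\}=\{1\}.
\]

Taking $H_0$ with property~$(T)$ gives (a). An element of $G'$ with finitely
many $N$-conjugates commutes with a positive power of each $h\in N^0$, so it is
trivial. This gives (b). The group $G'$ is acylindrically hyperbolic, and so is
its infinite normal subgroup $N$ \cite[Theorem~1.2 and Corollary~1.5]{Osin}.
By (b), $N$ has no nontrivial finite normal subgroup. For a countable
acylindrically hyperbolic group, this implies (c) \cite[Theorem~2.35]{DGO}.
Finally, a finitely generated group that is hyperbolic relative to an exact
subgroup is exact \cite{OzawaRH}. Let $G$ be the preimage of $\Gamma$ in $G'$.
\end{proof}

The group $Q$ is finitely generated by Proposition~\ref{prop:T}. Apply
Lemma~\ref{lem:rips} to $\Gamma=Q/\Lambda$, and let $\tG\subset G\times Q$
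consist of the pairs with the same image in $\Gamma$. It contains $N$ as a
normal subgroup and $\Lambda$ as a central subgroup, with $\tG/N\cong Q$ and
$\tG/\Lambda\cong G$. In particular, $\tG$ is exact. Write $\bar g$ for the
image in $G$ of $g\in\tG$, and $\lambda$ for the left regular representations.

\begin{proposition}\label{prop:diagonal}
There are a projection $p\in K(C^*_r(\tG),C^*_r(G))$ and a $*$-isomorphism
\[
\Psi:D\longrightarrow p\bigl(C^*_r(\tG)\tmax C^*_r(G)\bigr)p
\]
such that $\Psi(z)=(\lambda_z\otimes1)p$ for all $z\in\Lambda$.
\end{proposition}

\begin{proof}
Put $M=C^*_r(\tG)\tmax C^*_r(G)$, and define $\Delta:C^*(\tG)\to M$ by
$\Delta(g)=\lambda_g\otimes\lambda_{\bar g}$. Let $\pi$ be a unitary
representation of $\tG$. Since $\Lambda$ is amenable, Fell absorption shows
that $g\mapsto\lambda_{\bar g}\otimes\pi(g)$ extends to $C^*_r(\tG)$. This
representation on $\ell^2(G)\otimes\cH_\pi$ commutes with the right regular
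representation of $G$. In the resulting representation of $M$, the element
$\Delta(g)$ acts on $\delta_1\otimes\cH_\pi$ as $\pi(g)$. Thus $\Delta$ is
injective.

The Kazhdan projection $p_N$ is central in $C^*(\tG)$, and
$p_NC^*(\tG)\cong C^*(Q)$ canonically. Put $f=\Delta(p_N)$. The diagonal action
of the infinite group $N$ on $\ell^2(\tG)\otimes\ell^2(G)$ has no nonzero
invariant vector. So $f$ vanishes in the minimal tensor product.

We claim that $f(\lambda_g\otimes1)f=0$ for $g\notin\Lambda$. Let $\xi$ be a
unit vector in the range of $f$, in a faithful representation of $M$. The state
$\varphi(x)=\langle(x\otimes1)\xi,\xi\rangle$ on $C^*_r(\tG)$ is invariant under
conjugation by $N$. It restricts to a trace on $C^*_r(N)$, so
$\varphi(\lambda_h)=0$ for $h\in N\setminus\{1\}$, by (c). By (b), the element
$g$ has infinitely many $N$-conjugates $g'$. They all lie in the coset $gN$, so
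the vectors $(\lambda_{g'}\otimes1)\xi$ are orthonormal. Each has inner product
$\varphi(\lambda_g)$ with $\xi$. Bessel's inequality forces
$\varphi(\lambda_g)=0$, and the claim follows by polarization.

Now $\lambda_g\otimes\lambda_{\bar h}=(\lambda_{gh^{-1}}\otimes1)\Delta(h)$,
and $\lambda_z\otimes1=\Delta(z)$ for $z\in\Lambda$. The claim therefore gives
$fMf=\Delta(p_NC^*(\tG))\cong C^*(Q)$. Compose this identification with the
isomorphism $\psi$ of Proposition~\ref{prop:corner}.
\end{proof}

\section{The prescribed corner}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $(b_j)$ be a dense sequence in the positive cone of $C^*(\F_\infty)$, and
enumerate the elements $(b_j-1/k)_+$, for $j,k\ge1$, as $(a_n)$. Every closed
ideal $J$ is generated by the $a_n$ that it contains. Indeed, if $x\in J$ is
positive and $\norm{b_j-x}<1/k$, then $(b_j-1/k)_+$ belongs to $J$ and is within
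$2/k$ of $x$.

Let $D$ be the universal unital $C^*$-algebra generated by a unital image of
$C^*(\F_\infty)$ and central self-adjoint unitaries $z_n$, subject to
$(1-z_n)a_n=0$. Let $\Lambda$ be the group generated by the $z_n$. Apply
Proposition~\ref{prop:diagonal} to this pair, and put $E'=C^*_r(G)$. Let
$B\in\mathfrak C$ be the algebra that Proposition~\ref{prop:factors} assigns to
$E'$. None of these choices depends on $C$.

The case $C=0$ is trivial, so write $C=C^*(\F_\infty)/J$ with $J$ proper. Put
$\varepsilon_n=-1$ if $a_n\in J$, and $\varepsilon_n=1$ otherwise. Then $C$ is
the quotient of $D$ by the ideal $J_D$ generated by the elements
$z_n-\varepsilon_n$. Let $E_C$ be the quotient of $C^*_r(\tG)$ by the ideal
generated by the elements $\lambda_{z_n}-\varepsilon_n$. It is exact, being a
quotient of an exact algebra.

The kernel $J'$ of $C^*_r(\tG)\tmax E'\to E_C\tmax E'$ is generated by the
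central elements $(\lambda_{z_n}-\varepsilon_n)\otimes1$. With $p$ and $\Psi$
from Proposition~\ref{prop:diagonal}, we therefore have $pJ'p=\Psi(J_D)$. The
image of $p$ lies in $K(E_C,E')$, and its corner is $D/J_D\cong C$.

Put $E=E_C\oplus E'$. The algebra $K(E_C,E')$ is a direct summand of both
$K(E,E')$ and $K(E,E)$, so $C$ is a corner of each. Let $A\in\mathfrak C$ be the
algebra that Proposition~\ref{prop:factors} assigns to $E$. Applying that
proposition in the first variable makes $C$ a corner of $K(A,E')$ and of
$K(A,E)$. Since $A$ is exact, we can apply it again in the second variable. This
makes $C$ a corner of $K(A,B)$ and of $K(A,A)$, as required. The last assertion
of the theorem follows by passing to unitizations.
\end{proof}

\begin{remark}\label{rem:sharp}
Three natural strengthenings of Theorem~\ref{thm:main} are false. Neither factor
can be required to be nuclear, since the product and all its corners would then
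be quasidiagonal. The factors cannot both be independent of $C$, since a
separable algebra has only countably many corners up to isomorphism. Finally,
the projections cannot be required to be full. The tensor product has a tracial
state, so each full corner has one, whereas $C$ need not.
\end{remark}

\end{document}
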